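\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\X}{\widetilde X}
\newcommand{\Ct}{\widetilde C}
\newcommand{\HH}{\mathbb H}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\vol}{vol}

\title{Closed hyperbolic 3-manifolds have fibred covers\\ of elementary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a closed orientable hyperbolic $3$-manifold triangulated with $t$ tetrahedra has a fibred cover whose degree is at most a tower of exponentials in $t$ of universally bounded height. The argument includes a new proof of Agol's theorem that compact non-positively curved cube complexes with hyperbolic fundamental group are virtually special.
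\end{abstract}

\tableofcontents

\section{Introduction}

A closed $3$-manifold is \emph{fibred} if it is a surface bundle over the circle. Thurston \cite[Question~18]{Th} asked whether every closed hyperbolic $3$-manifold has a fibred finite cover. Agol \cite{A08,A13} proved that it does, building on work of Kahn and Markovic \cite{KM}, Bergeron and Wise \cite{BW}, Haglund and Wise \cite{HW08,HW12}, and Wise \cite{W}. Baroni \cite{B} has recently shown that, once such a cover is given, its fibredness can be certified in polynomial time. Neither result says how large the cover needs to be. We prove the following bound (see Section~\ref{sec:final}).

\begin{theoremintro}\label{thm:A}
There is a universal constant $k$ such that every closed orientable hyperbolic $3$-manifold triangulated with $t$ tetrahedra has a fibred cover of degree at most $\exp^k(t)$.
\end{theoremintro}

Here $\exp^k$ is the $k$-fold iterate of $x\mapsto 2^x$. We call a function \emph{elementary} if it is bounded by some $\exp^k$. A fibred cover is Haken and has positive first Betti number, so Theorem~\ref{thm:A} gives the same bound in the virtual Haken theorem. It also shows that a fibred cover can be found in elementary time, by listing covers in order of degree and testing each with \cite{B}.

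The main step concerns cube complexes, and it yields the following as well (see Section~\ref{sec:special}).

\begin{theoremintro}\label{thm:B}
For every $d$ there is an elementary function $\Phi_d$ with the following property. Let $X$ be a compact connected non-positively curved cube complex of dimension at most $d$, with two-sided hyperplanes and at most $n$ cubes. If the $1$-skeleton of its universal cover is $n$-hyperbolic, then $X$ has a special cover of degree at most $\Phi_d(n)$.
\end{theoremintro}

Two-sidedness can always be arranged by subdividing once. The closest earlier results that we know of are these:
\begin{enumerate}
\item the covers in both theorems exist, by \cite{A13};
\item consequently their degrees are bounded by a computable function, since one can search for them, although this gives no information on its growth;
\item explicit bounds on the degree of a special cover are known for some families of arithmetic manifolds \cite{Chu,DMP}, by comparison with right-angled reflection groups.
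\end{enumerate}

One might try to prove Theorem~\ref{thm:A} by following the constants through Agol's argument. That argument contains two long inductions: one on the height of a surface subgroup, by repeated Dehn filling, and one along a hierarchy. Their lengths depend on the manifold, and each step passes to a finite-index subgroup. Even at the cost of one exponential per step, the resulting tower would have unbounded height. Similarly, Agol's fibring criterion \cite{A08} finds a fibration somewhere in an infinite tower of covers, without saying where.

Our proof uses neither Dehn filling nor hierarchies, and it does not use the virtual specialness theorems of Agol and Wise. We first construct a \emph{scaffold}: a compact partial cover of the cube complex which has the desired properties near its centre, and in which every hyperplane near the centre is complete. This takes many steps, but each step only multiplies the size by a constant (Proposition~\ref{prop:complete}). We then turn the scaffold into a special cover in a single step (Proposition~\ref{prop:cover}); an overview is given in Section~\ref{sec:overview}. Finally, we locate the fibration using the guts of least-weight normal surfaces.

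Several ingredients are borrowed. Lemma~\ref{lem:fold} is a version of Scott's reflection trick \cite{Sc} and of the canonical completion of \cite{HW08}, in the form of Shepherd's imitator \cite{Sh}. Proposition~\ref{prop:complete} is a combination theorem in the spirit of \cite{G,BC}. The idea of distinguishing nearby hyperplanes by colours is Agol's, and the hash function in Section~\ref{sec:special} is the one used by Cole and Vishkin \cite{CV}. Section~\ref{sec:cubulation} follows \cite{KM,KW,BW}, keeping track of constants. Section~\ref{sec:fibres} follows the strategy of \cite{A08}, replacing sutured hierarchies with the normal surfaces of \cite{TW} and with the decomposition into guts and parallelity bundle that is also used in \cite{B}.

We have not tried to optimise $k$, and we do not treat manifolds with cusps.

\paragraph{Conventions and notation.}
\begin{itemize}
\item A quantity is \emph{elementary} if it is bounded by a fixed elementary function of the parameter under discussion ($n$ or $t$).
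\item We use freely that the constants in the Morse lemma, and in the quasi-isometry invariance of hyperbolicity, are elementary in the constants given.
\item Cube complexes are non-positively curved and their hyperplanes are two-sided.
\item Distances in a cube complex are measured in the $1$-skeleton, and $|X|$ is the number of vertices of $X$.
\item An \emph{edge at $v$} is an oriented edge with initial vertex $v$.
\end{itemize}

\section{Cube complexes}

\subsection{Hyperplanes, gates, and cores}

Let $X$ be a compact connected cube complex of dimension $d$, with universal cover $\X$ and deck group $G$. We refer to \cite{HW08,Ha} for background. We write $N(h)$ for the carrier of a hyperplane $h$ of $\X$, and $\dist(h,h')$ for the distance between $N(h)$ and $N(h')$. A hyperplane \emph{crosses} a subcomplex if it is dual to one of its edges. We use the following standard facts about convex subcomplexes $Z$ and $Z'$.
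\begin{itemize}
\item The distance between $Z$ and $Z'$ is the number of hyperplanes separating them.
\item The gate map $\pi_Z$ is $1$-Lipschitz. A hyperplane separates $\pi_Z(p)$ from $\pi_Z(q)$ if and only if it crosses $Z$ and separates $p$ from $q$. If $Z'$ meets $Z$, then $\pi_Z(Z')=Z\cap Z'$.
\item Two hyperplanes that cross $Z$ and cross each other do so inside $Z$.
\item The union $Z^{+1}$ of the cubes meeting $Z$ is convex. Its iterate $Z^{+r}$ contains the $r$-neighbourhood of $Z$ and lies in the $dr$-neighbourhood.
\item Among more than $d(r-1)$ hyperplanes crossed by a geodesic, some $r$ are pairwise disjoint. We call these a \emph{chain}.
\end{itemize}

\begin{definition}[Special complex]
A cube complex is \emph{special at} a vertex $v$ if distinct edges at $v$ are dual to distinct hyperplanes, and two edges at $v$ span a square whenever their hyperplanes cross. It is \emph{special} if this holds at every vertex.
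\end{definition}

This condition passes to covers, and it implies specialness in the sense of \cite{HW08}.

\begin{definition}[Cores and slots]
A \emph{core} is a compact, possibly disconnected, cube complex $E$ with a local isometry to $X$. A vertex $s$ of $E$ mapping to $v$ is a \emph{slot over $v$}. If an edge path $\gamma$ from $v$ lifts at $s$, we write $s\gamma$ for the endpoint of the lift.
\end{definition}

We use the same notation when $\gamma$ is a path in $\X$, by projecting it to $X$. The universal cover of a connected core $C$ is a convex subcomplex $\Ct\subseteq\X$. Hence $s\gamma$, when defined, depends only on the homotopy class of $\gamma$.

\subsection{Folding onto a convex subcomplex}

\begin{lemma}[Folding]\label{lem:fold}
Let $H$ act freely on a CAT(0) cube complex $Y$, and let $K$ be a normal subgroup of finite index with $Y/K$ special. Label each hyperplane, and each edge dual to it, by its $K$-orbit. Let $I\le H$ preserve a convex subcomplex $Z$, with $m$ orbits of vertices. Then there are a map $\varphi\colon Y^{(0)}\to Z^{(0)}$, a subgroup $I\le H'\le H$ of index at most $m[H:K]$, and a retraction $r\colon H'\to I$, such that:
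\begin{enumerate}
\item $\varphi$ is the identity on $Z$;
\item if $pp'$ is an edge with label $\lambda$, then $\varphi(p')$ is the other end of the edge of $Z$ at $\varphi(p)$ with label $\lambda$ if there is one, and $\varphi(p')=\varphi(p)$ otherwise;
\item $\varphi\circ g=r(g)\circ\varphi$ and $r(g)\in gK$ for all $g\in H'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\iota_\lambda$ be the involution of $Z^{(0)}$ that swaps the ends of each edge of $Z$ labelled $\lambda$ and fixes all other vertices. Suppose that hyperplanes labelled $\lambda$ and $\mu$ cross. By specialness and convexity, two edges of $Z$ at a common vertex with these labels span a square of $Z$. Hence $\iota_\lambda$ and $\iota_\mu$ commute.

Fix a vertex $v\in Z$. Since $Y$ is simply connected, for each $k\in H/K$ and $z\in Z^{(0)}$ there is a unique map $Y^{(0)}\to Z^{(0)}$ that sends $v$ to $z$ and changes by $\iota_{k\lambda}$ across each edge labelled $\lambda$. Let $\varphi$ be the map with $k=1$ and $z=v$. The group $H$ acts on these maps by precomposition, and $I$ acts freely by postcomposition, with $m[H:K]$ orbits. Let $H'$ be the stabiliser of the orbit $I\varphi$, and define $r$ by $\varphi\circ g=r(g)\circ\varphi$.
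\end{proof}

Commuting involutions preserve each other's fixed sets, so each hyperplane $y$ of $Y$ is of one of two kinds. It is \emph{idle} if $\varphi$ collapses all its dual edges. It is \emph{active} if $\varphi$ sends them to edges dual to a single hyperplane $\varphi(y)$, which has the same label as $y$. We record three immediate consequences.
\begin{itemize}
\item[(F1)] A hyperplane $y$ crossing $Z$ is active, with $\varphi(y)=y$. The $H'$-translates of active hyperplanes are active.
\item[(F2)] The map $\varphi$ is $1$-Lipschitz, and it sends crossing active hyperplanes to crossing hyperplanes.
\item[(F3)] If $g\in H'$ and $gZ$ meets $Z$, then $g=r(g)\in I$.
\end{itemize}

\begin{lemma}[Separating double cosets]\label{lem:dc}
Let $\Sigma$ be a compact connected special cube complex. Let $P,Q\le\pi_1(\Sigma)$ preserve intersecting convex subcomplexes $Z,Z'$ of $\widetilde\Sigma$ respectively, each with at most $m$ orbits of vertices. Then there is a subgroup of index at most $m^3$ in which every element $g$ with $gZ'\cap Z\neq\emptyset$ lies in $PQ$.
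\end{lemma}
\begin{proof}
First fold onto $Z'$, with $H=K=\pi_1(\Sigma)$ and $I=Q$, and call the resulting subgroup $K_1$. Let $e$ be an edge at a vertex of $Z'$ that is dual to a $K_1$-translate of a hyperplane crossing $Z'$. By (F1), it folds to an edge of $Z'$ with the same initial vertex and label. Hence $e$ lies in $Z'$.

Now fold onto $Z$, with $H=K=K_1$ and $I=P\cap K_1$, obtaining $\varphi$ and $r\colon K_2\to I$. Let $g\in K_2$ and $p\in Z\cap gZ'$. Join a vertex of $Z\cap Z'$ to $g^{-1}p$ by a path in $Z'$. By the previous paragraph, the image of this path under $\varphi$ stays in $Z'$. So $Z'$ contains both $g^{-1}p$ and $r(g)^{-1}p$. Applying (F3) to the first folding gives $r(g)^{-1}g\in Q$.
\end{proof}

\subsection{Covers of a thickened hyperplane}

\begin{definition}[Tame complex]
The complex $X$ is \emph{$n$-tame} if it has at most $n$ cubes, the $1$-skeleton of $\X$ is $n$-hyperbolic, and the following holds for each hyperplane $h$ of $\X$. There are a special cube complex $\Sigma$ with at most $n$ cubes, an identification of $\pi_1(\Sigma)$ with a subgroup of index at most $n$ in $\Stab(h)$, and an equivariant $(n,n)$-quasi-isometry $\widetilde\Sigma\to N(h)$.
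\end{definition}

Until the end of Section~\ref{sec:cover}, we assume that $X$ is $n$-tame. Two long chains that cross each other span a large flat rectangle (see \cite{Ge}). Hence there is an elementary $D\ge1$ with the following property.
\begin{itemize}
\item[(H)] Let $\mathcal A$ and $\mathcal B$ each be a set of hyperplanes crossed by some geodesic. If every member of $\mathcal A$ crosses every member of $\mathcal B$, then one of the two sets has at most $D$ members.
\end{itemize}
We fix the constants
\[
\kappa=D+4d(D+1),\qquad m_0=d(D+3),\qquad \rho=2m_0+3D,\qquad \Lambda=\kappa+\rho.
\]
Given a hyperplane $h$, we write $H=\Stab(h)$ and $Y=N(h)^{+(D+1)}$.

\begin{lemma}[Bounded projections]\label{lem:proj}
If a hyperplane $y$ does not cross $Y$, then $\pi_Y(N(y))$ has diameter at most $\kappa$. If $g\in G$ and $\dist(h,gh)>D$, then the same holds for $\pi_Y(gY)$.
\end{lemma}
\begin{proof}
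Consider the hyperplanes separating two vertices of $\pi_Y(gY)$. They separate two vertices of $Y$ and two vertices of $gY$. Since $Y$ lies within distance $d(D+1)$ of $N(h)$, all but $4d(D+1)$ of them cross both $N(h)$ and $N(gh)$. These cross each of the more than $D$ hyperplanes separating the two carriers, so by (H) there are at most $D$ of them. The first statement is proved in the same way, as $\dist(h,y)>D$.
\end{proof}

\begin{lemma}[Two subgroups of a hyperplane stabiliser]\label{lem:base}
There are normal subgroups $H_1\le H_0$ of $H$, of elementary index, such that the following hold for all hyperplanes $x,x',y,y'$ crossing $Y$.
\begin{itemize}
\item[\rm(B0)] Each non-trivial element of $H_0$ moves every vertex of $\X$ by more than $\Lambda$.
\item[\rm(B1)] If $g\in H_0$, and $y'$ and $gy'$ are both within distance $\rho$ of $y$, then the pairs $(y,y')$ and $(y,gy')$ lie in the same $H$-orbit.
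\item[\rm(B2)] If $\dist(x,x')\le\rho$, and each of $x$ and $x'$ crosses a member of $H_1y$, then some member of $H_0y$ crosses both.
\end{itemize}
\end{lemma}
\begin{proof}
There is an elementary number of $H$-orbits of vertices of $Y$, and of pairs of hyperplanes of $Y$ at distance at most $\rho$. It is therefore enough to find a subgroup of elementary index for one representative of each orbit, and then take the normal core of the intersection.

For (B1), let $P$ and $Q$ be the stabilisers of $y$ and $y'$ in $\pi_1(\Sigma)$. They act on $N(y)\cap Y$ and $N(y')\cap Y$ with an elementary number of orbits. The images of these two sets under an equivariant quasi-isometry $Y\to\widetilde\Sigma$ are quasiconvex. The convex hull of a quasiconvex set lies within a bounded distance of it \cite{Ha,SW}, and this distance is elementary. We can therefore enlarge the two images to convex subcomplexes $Z$ and $Z'$, still with an elementary number of orbits, so that $\dist(y,gy')\le\rho$ implies $gZ'\cap Z\ne\emptyset$. Now apply Lemma~\ref{lem:dc}.

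For (B0), use the same argument with $P$ and $Q$ trivial. It is enough to consider vertices of $Y$, because $\pi_Y$ is $H$-equivariant and $1$-Lipschitz. This defines $H_0$. By (B1), the complex $Y/H_0$ is special.

For (B2), apply Lemma~\ref{lem:fold} to the action of $H_0$ on $Y$, with $K=H_0$, $Z=Y\cap N(x)^{+(\rho+1)}$, and $I=\Stab_{H_0}(x)$. Both $x$ and $x'$ cross $Z$. Suppose that $y$ crosses $x$ and that $gy$ crosses $x'$, with $g$ in the resulting subgroup. By (F1) and (F2), the hyperplane $\varphi(gy)=r(g)y$ crosses $x'$. It also crosses $r(g)x=x$.
\end{proof}

\section{Completing hyperplanes}

\subsection{Clean subgroups}

\begin{definition}[Clean subgroup]
A subgroup $J\le G$ is \emph{clean} if:
\begin{itemize}
\item[(C1)] each non-trivial element of $J$ moves every vertex of $\X$ by more than $\Lambda$;
\item[(C2)] for all $g\in J$ and all hyperplanes $y$, either $gy=y$ or $\dist(y,gy)>D$.
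\end{itemize}
A connected core is \emph{clean} if its fundamental group is clean.
\end{definition}

For a subgroup of $H$, condition (C1) implies (C2) for the hyperplanes $y$ that do not cross $Y$. Indeed, if $\dist(y,gy)\le D$, then $g$ moves a vertex of $\pi_Y(N(y))$ by at most $\kappa+D$. Together with (B0) and (B1), this shows that $H_0$ is clean.

We will need to fold with respect to subgroups $I$ that are not contained in $H_0$. The purpose of (B2) is to control this situation.

\begin{lemma}[Folding a clean subgroup]\label{lem:cleanfold}
Let $I\le H$ be clean and act cocompactly on a convex subcomplex $Z\subseteq Y$. Apply Lemma~\ref{lem:fold} with $K=H_1$. Then $H'$ satisfies {\rm(C1)}, and it satisfies {\rm(C2)} for every hyperplane that is idle or does not cross $Y$.
\end{lemma}
\begin{proof}
If $g\in H'$ moves $p$ by at most $\Lambda$, then $r(g)$ moves $\varphi(\pi_Y(p))$ by at most $\Lambda$. Hence $r(g)=1$, so $g\in H_1$, and $g=1$ by (B0). This proves (C1), and it remains to consider idle hyperplanes.

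Suppose that $y$ is idle, $g\in H'$, $gy\neq y$, and $\dist(y,gy)\le D$. Let $i=r(g)$. Since $H_0$ is clean, we have $i\ne1$. Choose $p\in N(y)\cap Y$ and $p'\in N(gy)\cap Y$ at distance at most $D$, and set $q=\varphi(p)$ and $q'=\varphi(g^{-1}p')$. Then
\[
\dist(q,iq')\le D,\qquad\text{and hence}\qquad \dist(q,q')>\Lambda-D\ge m_0.
\]
Let $\sigma$ be a geodesic from $q$ to $q'$. Folding a path from $p$ to $g^{-1}p'$ in $N(y)\cap Y$, and using that $y$ is idle, we see that each hyperplane crossing $\sigma$ crosses a member of $H_1y$.

The first $m_0$ edges of $\sigma$ cross a chain of $D+3$ hyperplanes. By (B2), some $y^*\in H_0y$ crosses both ends of this chain, and hence all of it. A hyperplane separating these $m_0$ edges from $N(y^*)$ also crosses the whole chain. By (H), we get $\dist(q,N(y^*))\le m_0+D$.

We claim that the same bound holds along all of $\sigma$. If it holds at a vertex, then the hyperplane dual to the next edge is within distance $\rho$ of $y^*$ and crosses an $H_0$-translate of $y^*$. By (B1) it crosses $y^*$, so the distance to $N(y^*)$ does not change along that edge. In particular the bound holds at $q'$, and
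\[
\dist(y^*,iy^*)\le 2(m_0+D)+D=\rho.
\]
Write $y^*=ky$ with $k\in H_0$. Then $k^{-1}ik\in H_0g$, so (B1) shows that $(y^*,iy^*)$ lies in the same $H$-orbit as $(y,gy)$. This contradicts (C2) for $I$.
\end{proof}

\subsection{Completing one hyperplane}

\begin{proposition}[Completing a hyperplane]\label{prop:complete}
There is an elementary constant $c$, depending only on $n$, with the following property. Let $C$ be a clean core, and let $h$ be a hyperplane whose carrier meets $\Ct$. Then $C$ embeds in a clean core $C'$ such that:
\begin{enumerate}
\item $N(h)\subseteq\Ct'$;
\item $|C'|\le c|C|$;
\item if $\X/\pi_1(C)$ is special at a vertex of $C$, then so is $\X/\pi_1(C')$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $J=\pi_1(C)$, $I=J\cap H$, and $W=\Ct\cap Y=\pi_Y(\Ct)$. Define
\[
\ell(p)=\dist(\pi_Y(p),W),\qquad a=2\kappa+D+1,\qquad L=a+10\Lambda,\qquad Z=Y\cap W^{+(L+3\Lambda)}.
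\]
The function $\ell$ is $I$-invariant and $1$-Lipschitz. A vertex lies in an elementary number of translates $jY$, indexed by $j\in J/I$. So the number of $I$-orbits of vertices of $W$, and hence of $Z$, is at most an elementary multiple of $|C|$. Fold onto $Z$ as in Lemma~\ref{lem:cleanfold}. Then $|Y/H'|$ is also at most an elementary multiple of $|C|$.

\paragraph{Gluing two covers.}
By (F3), the map $\X/I\to\X/H'$ is injective on $\{\ell\le L+3\Lambda\}$. We claim that $\X/I\to\X/J$ is injective on $\{\ell\ge a\}$.

Suppose that $\ell(p)\ge a$ and $\ell(j^{-1}p)\ge a$ for some $j\in J\setminus I$. At least $a$ hyperplanes cross $Y$ and separate $p$ from $\Ct$. By (C2) and Lemma~\ref{lem:proj}, at most $\kappa$ of them cross $jY$. So more than $D$ hyperplanes cross $Y$ and separate $p$ from $\Ct\cup jY$. Symmetrically, more than $D$ hyperplanes cross $jY$ and separate $p$ from $\Ct\cup Y$. A hyperplane of the first kind crosses one of the second kind, since the four quadrants they define meet $\{p\}$, $\Ct$, $Y$, and $jY$ respectively. This contradicts (H), and proves the claim.

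Let $U$ be obtained from $\X/J$ by deleting the vertices in the image of $\{\ell>L\}$. Let $V$ be obtained from $\X/H'$ by deleting those in the image of $\{\ell\le a\}$. Both contain a copy of the collar $\{a<\ell\le L\}/I$, and we glue them along it to obtain a complex $X'$. Each ball of radius $4\Lambda$ in $X'$ is a ball of $\X/J$ lying in $U$, or a ball of $\X/H'$ lying in $V$. Hence $X'$ covers $X$. It contains $C$, and it has no essential loop of length at most $\Lambda$.

\paragraph{The hyperplanes of $X'$.}
For a hyperplane $y$ of $\X$, define $\psi(y)$ as follows. If $y$ crosses $Y$ and is active, let $\psi(y)=\varphi(y)$. If $y$ does not cross $Y$, and the carrier of some $H'$-translate of $y$ meets $\{\ell\le L\}$, let $\psi(y)$ be that translate. Otherwise leave $\psi(y)$ undefined. In the second case $\ell$ varies by at most $\kappa$ on the carrier, so the translate is unique up to the action of $I$.

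Suppose that $y\ne y'$, $\dist(y,y')\le D$, and $\psi$ is defined on both. Then
\begin{equation}\label{eq:psi}
\text{\parbox{0.8\textwidth}{$\psi(y)$ and $\psi(y')$ can be chosen to be distinct and at distance at most $D$, and to cross if $y$ and $y'$ do.}}
\end{equation}
If both cross $Y$, this follows from (F2), since their labels are distinct. Otherwise, we can translate the pair by $H'$ so that both have dual edges in $\{\ell\le L+\kappa+D+1\}$, and then we may take $\psi(y)=y$ and $\psi(y')=y'$.

Assign to each edge of $U$ its hyperplane in $\X/J$. Assign to each edge of $V$, with a lift dual to $y$, the image of $\psi(y)$ in $\X/J$, or the symbol $*$ if $\psi(y)$ is undefined. The two rules agree on the collar, and each square of $X'$ lies in $U$ or $V$. Therefore this assignment, which we call $\Psi$, is constant on each hyperplane of $X'$.

It follows that edges of $U$ dual to distinct hyperplanes of $\X/J$ are dual to distinct hyperplanes of $X'$. By \eqref{eq:psi}, if these hyperplanes cross in $X'$, then they cross in $\X/J$. So $X'$ is special at each vertex of $C$ at which $\X/J$ is special.

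Now suppose that (C2) fails for $X'$. Then a path of length at most $D$ joins two edges dual to the same hyperplane of $X'$, and its lift joins distinct hyperplanes $y$ and $y'$. If this configuration lies in $U$, then $\Psi$ shows that (C2) fails for $J$. If it lies in $V$ and the value of $\Psi$ is not $*$, we reach the same conclusion by \eqref{eq:psi}. In the remaining case, the hyperplane has no dual edge in $U$, so $y'\in H'y$. As $y$ is idle or does not cross $Y$, this contradicts Lemma~\ref{lem:cleanfold}.

\paragraph{The core $C'$.}
Let $B$ be the convex hull of the connected set $\Ct\cup JY$. We claim that $B$ and $Y$ agree on $\{\ell\ge a\}$. Let $p\in B\setminus Y$, and let $y$ be a hyperplane adjacent to $\pi_Y(p)$ that separates $p$ from $Y$. It crosses $B$, so it crosses $\Ct$ or some $jY$ with $j\notin I$. By Lemma~\ref{lem:proj}, the vertex $\pi_Y(p)$ is within distance $\kappa$ of $W$ or of $\pi_Y(jY)$. The latter set meets $W$ and has diameter at most $\kappa$. Thus $\ell(p)\le2\kappa<a$, as claimed.

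Consequently $(B/J)\cap U$ and $(Y/H')\cap V$ fit together to form a locally convex subcomplex of $X'$. Let $C'$ be its component containing $C$. There is a map $Y/H'\to C'$, defined through $U$ on $\{\ell\le L\}$ and through $V$ elsewhere, so $Y\subseteq\Ct'$. Since $\X/\pi_1(C')$ covers a component of $X'$, the group $\pi_1(C')$ is clean and the third statement holds.

It remains to bound the size of $(B/J)\cap U$. Let $p\in B$ project into $U$, and consider a chain separating $p$ from $\Ct$. Its member closest to $p$ crosses some $jY$. Since $jY$ meets $\Ct$, the whole chain crosses $jY$, so its length is at most $\ell(j^{-1}p)\le L$. Hence $\dist(p,\Ct)\le dL$. Thus $C'$ is compact, and the second statement follows.
\end{proof}

\section{The special cover}\label{sec:cover}

\subsection{Overview of the construction}\label{sec:overview}

A finite cover of $X$ amounts to a finite set of \emph{states} over each vertex, together with a bijection for each edge, such that these bijections commute around squares. A core provides such data, except that its bijections are only partially defined: some slots disappear as we cross an edge, and others appear.

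We give each slot an identifier, which it keeps for as long as it exists. If the core is special near its centre, these identifiers force the cover to be special. The difficulty is to supply identifiers for the slots that appear, in a way that is reversible and consistent around squares.

To do this, a state carries a finite table of identifiers. The row in use is selected by a \emph{name}, which is computed from the current identifiers. Crossing a hyperplane swaps entries between the rows named on its two sides, at all places along the hyperplane at once. This is well defined provided that a name never recurs along two crossing hyperplanes by accident, and a scaffold is a core that guarantees this. The construction refers to itself, since the number of identifiers needed depends on the number of names, and vice versa. It closes up because names can be exponentially shorter than identifiers.

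\subsection{Definition of a scaffold}

A \emph{wall path} is an edge path in $X$ that lifts to the carrier of a hyperplane of $\X$. A \emph{fork} consists of:
\begin{itemize}
\item hyperplanes $h$ and $h'$ of $\X$ that are equal or cross;
\item a vertex $\tilde v\in N(h)\cap N(h')$;
\item paths $\gamma\subseteq N(h)$ and $\gamma'\subseteq N(h')$ starting at $\tilde v$ and ending over the same vertex $u$ of $X$.
\end{itemize}
Its \emph{terminal edges} are the edges at $u$ obtained by projecting the edge dual to $h$ at the end of $\gamma$ and the edge dual to $h'$ at the end of $\gamma'$. Its \emph{loop} is the loop $\gamma^{-1}\gamma'$ at $u$.

\begin{definition}[Scaffold]
A \emph{scaffold} is a core $E$ in which each slot has a \emph{level} in $\{0,\dots,10\}$, such that the following hold.
\begin{itemize}
\item[(S1)] Every wall path lifts at every slot of level at most $9$ over its initial vertex, and the levels at the two ends of the lift differ by at most $1$.
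\item[(S2)] Suppose that the loop of a fork fixes every slot of level at most $3$ over $u$. Then:
\begin{itemize}
\item[(a)] the terminal edges are equal if $h=h'$, and span a square otherwise;
\item[(b)] the loop fixes every slot of level at most $6$ over $u$.
\end{itemize}
\end{itemize}
\end{definition}

\subsection{Construction of a scaffold}

\begin{proposition}[Existence of a scaffold]\label{prop:scaffold}
There is a scaffold $E$ with $|E|$ elementary.
\end{proposition}
\begin{proof}
Let $h$ range over representatives of the $G$-orbits of hyperplanes. The core $C_0=Y/H_0$ is clean. By (B1), the cover $\X/H_0$ is special at every vertex of $A_h=N(h)/H_0$.

Given $C_i$, there are at most $2n|C_i|$ orbits under $\pi_1(C_i)$ of hyperplanes whose carriers meet $\Ct_i$. Apply Proposition~\ref{prop:complete} to a representative of each in turn, and call the result $C_{i+1}$. Then
\[
|C_{i+1}|\le c^{2n|C_i|}\,|C_i|,
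\]
and every wall path starting at a slot of $C_i$ lifts to $C_{i+1}$. Let $C_h=C_{10}$, and let the level of a slot be the least $i$ such that it lies in $C_i$. Then $C_h$ has elementary size and satisfies (S1). The cover $X_h=\X/\pi_1(C_h)$ is special at every vertex of $A_h$.

\paragraph{Adding tokens.}
Let $Q\to A_h$ be a local isometry, with $Q$ compact. Each hyperplane of $X_h$ defines an involution of $Q^{(0)}$, which swaps the ends of the edges whose images are dual to it. As in Lemma~\ref{lem:fold}, specialness at the vertices of $A_h$ implies that these involutions are well defined, and that they commute for crossing hyperplanes.

They therefore define a finite cover $C_h[Q]$ of $C_h$. Its vertices are the pairs $(z,q)\in C_h^{(0)}\times Q^{(0)}$, and when $z$ crosses a hyperplane, the \emph{token} $q$ is moved by the corresponding involution. We give $(z,q)$ the level of $z$. A hyperplane crossing $A_h$ has its carrier in $C_1$, so the token can only move while $z$ has level at most $1$.

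Using fibre products over $X$, define
\[
E_0=\bigsqcup_h C_h,\qquad E_1=\bigsqcup_h C_h[A_h\times_X E_0],\qquad E_2=\bigsqcup_h C_h[A_h\times_X E_1].
\]
The core $E=E_0\sqcup E_1\sqcup E_2$ has elementary size and satisfies (S1).

\paragraph{Property (S2)(a).}
Consider a fork as in (S2), and let $v$ be the image of $\tilde v$. The hypothesis implies that
\begin{equation}\label{eq:level0}
s\gamma=s\gamma'\qquad\text{for every slot $s$ of level $0$ over $v$.}
\end{equation}
After identifying $h$ and $h'$ with their representatives, the vertex $\tilde v$ determines slots $z\in A_h$ and $z'\in A_{h'}$. Paths in $N(h)$ lift at $z$ to paths in $A_h$, and similarly for $h'$. The terminal edges lift to edges at $z\gamma=z\gamma'\in A_h$, dual to the images of $h$ and $h'$ in $X_h$. If $h\ne h'$, these images cross, and they are distinct because $X_h$ is special at $z$. Specialness at $z\gamma$ now gives (a).

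\paragraph{Property (S2)(b).}
We first show that $s\gamma=s\gamma'$ for every slot $s$ of $E_0$ over $v$ of level at most $9$.

Lift $\gamma'$ to $C_h[A_h]$ at $(z,z)$. The token traces a path in $A_h$, which we lift to a path $\varepsilon\subseteq N(h)$ starting at $\tilde v$. We claim that $\varepsilon\subseteq N(h')$. Each hyperplane crossed by $\gamma'$ equals or crosses $h'$. So if the token is at a vertex of $N(h')$, specialness shows that its next edge is dual to $h'$ or spans a square with the edge dual to $h'$. The claim follows by induction.

Now let $s$ be a slot of $E_0$ or $E_1$ over $v$, of level at most $9$. The slot $(z,(z,s))$ lies in $E_1$ or $E_2$ and has level $0$. All paths in $N(h)$ starting at $\tilde v$ lift at $s$. Therefore $\gamma$ takes the token of this slot to $(z\gamma,s\gamma)$, while $\gamma'$ takes it to $(z\varepsilon,s\varepsilon)$. By \eqref{eq:level0},
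\begin{equation}\label{eq:eps}
s\gamma=s\varepsilon.
\end{equation}
For $s$ in $E_0$, apply \eqref{eq:level0} and \eqref{eq:eps} to the slot $s_1=(z',(z',s))$ of $E_1$. This gives $s_1\gamma'=s_1\gamma=s_1\varepsilon$. Both $\gamma'$ and $\varepsilon$ lie in $N(h')$, so comparing tokens yields $s\gamma'=s\varepsilon$. By \eqref{eq:eps} again, $s\gamma'=s\gamma$.

It follows that the loop fixes every slot of $E_0$ over $u$ of level at most $6$. Finally, consider a slot $(z_0,q)$ of $E_1$ or $E_2$ over $u$, of level $4$, $5$, or $6$. The lift of the loop stays at level at least $2$, so $q$ does not move, and we have just seen that $z_0$ is fixed. The slots of lower level are fixed by hypothesis.
\end{proof}

\subsection{From a scaffold to a special cover}\label{sec:special}

\begin{proposition}[The cover defined by a scaffold]\label{prop:cover}
If $X$ has a scaffold $E$, then it has a special cover whose degree is elementary in $|E|$.
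\end{proposition}
\begin{proof}
Let $b=|E|^4+100$, so that $|E|\,(2b)^{|E|^2}\le2^b$. An \emph{identifier} is an element of $\{0,1\}^b$. For distinct identifiers $x$ and $y$, let $\chi(x,y)=(i,x_i)$, where $i$ is the first position in which they differ. Then
\begin{equation}\label{eq:hash}
\chi(x,y)\neq\chi(z,x)\qquad\text{whenever both sides are defined.}
\end{equation}

A \emph{name} over a vertex $u$ of $X$ is a function assigning an element of $\{1,\dots,b\}\times\{0,1\}$ to each ordered pair of distinct slots over $u$ of level at most $5$. Names over different vertices are regarded as different. An injective assignment $f$ of identifiers to these slots determines a name $\chi(f)$, by applying $\chi$ to each pair. A \emph{cell} is a pair $(\nu,s)$ consisting of a name and a slot over the same vertex. There are at most $2^b$ cells.

A \emph{state} over $v$ is a pair $(\nu,T)$, where $\nu$ is a name over $v$ and $T$ is an injective map from cells to identifiers, such that $f=T(\nu,\cdot)$ satisfies $\chi(f)=\nu$. States exist, since we can choose $f$ first and then extend it. Their number is elementary in $|E|$.

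\paragraph{Names along hyperplanes.}
Fix a state over $v$, a lift $\tilde v$, and a hyperplane $h$ with $\tilde v\in N(h)$. For $p\in N(h)$, let $\gamma$ be a path from $\tilde v$ to $p$ in $N(h)$. By (S1), we can define $f_p(s)=f(s\gamma^{-1})$ for the slots $s$ of level at most $5$ over the image of $p$. We set $\nu(p)=\chi(f_p)$.

Let $h$ and $h'$ be equal or crossing hyperplanes whose carriers contain $\tilde v$. Suppose that $p\in N(h)$ and $p'\in N(h')$ satisfy $\nu(p)=\nu(p')$, and let $g\in G$ send $p'$ to $p$. We claim that:
\begin{itemize}
\item[(N1)] $gh'=h$ if $h=h'$, and $gh'$ crosses $h$ otherwise;
\item[(N2)] if $w\in N(h')$ shares a cube with $p'$, and $gw\in N(h)$, then $\nu(gw)=\nu(w)$.
\end{itemize}
Paths from $\tilde v$ to $p$ and $p'$ form a fork. Its loop sends a slot $s$ of level at most $3$ to a slot $s'$ of level at most $5$, and $f_p(s)=f_{p'}(s')$. If $s'\neq s$, then evaluating the two names on the pair $(s,s')$ contradicts \eqref{eq:hash}. So the hypothesis of (S2) holds, and (S2)(a) gives (N1). For (N2), a slot of level at most $5$ over the image of $w$ moves across the cube to a slot of level at most $6$ over the image of $p'$. By (S2)(b), the two paths of the fork carry the latter back to the same slot over $v$. Hence $f_{gw}=f_w$.

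\paragraph{The involutions $\tau_h$.}
For $p\in N(h)$, let $p^h$ be the adjacent vertex across $h$, and let $e_p$ be the edge from $p$ to $p^h$. Define a map on cells by
\[
\tau_h(\nu(p),s)=(\nu(p^h),se_p)\qquad\text{whenever $p\in N(h)$ and $se_p$ is defined,}
\]
and let $\tau_h$ fix all other cells. By (N1) and (N2) with $h'=h$, the name $\nu(p)$ determines both $\nu(p^h)$ and the image of $e_p$ in $X$. So $\tau_h$ is a well-defined involution.

We claim that $\tau_h$ and $\tau_{h'}$ commute when $h$ and $h'$ cross. Suppose that a name occurs on both carriers, say $\nu(p)=\nu(p')$ as above. By (N1), the hyperplanes $h$ and $gh'$ cross in a square with a corner at $p$. This square lies in $N(h)$, its translate by $g^{-1}$ lies in $N(h')$, and by (N2) corresponding corners have the same names.

On the cells with these names, $\tau_h$ and $\tau_{h'}$ act by moving the slot in the two directions of the square whenever this is possible. They commute there because $E\to X$ is a local isometry. This also shows that both involutions preserve the set of cells whose names occur on both carriers. Hence $\tau_h$ preserves the set of cells whose names occur only on $N(h)$, and $\tau_{h'}$ fixes that set pointwise. The same holds with $h$ and $h'$ exchanged, and the remaining cells are fixed by both. This proves the claim.

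\paragraph{The cover.}
Let $e$ be an edge at $v$, whose lift at $\tilde v$ is dual to $h$. Define
\[
(\nu,T)\,e=(\nu(\tilde v^h),\,T\circ\tau_h).
\]
The new assignment $f'$ satisfies $f'(se)=f(s)$ whenever $se$ is defined. By (S1), it therefore produces the same names as $f$ on every carrier containing the lift of $e$. This has three consequences.
\begin{itemize}
\item The new pair is a state.
\item The involution $\tau_h$ is unchanged, so the reverse edge restores $(\nu,T)$.
\item If $e$ spans a square with an edge dual to $h'$, then $\tau_{h'}$ and the names at the corners of the square are unchanged. Since $\tau_h\tau_{h'}=\tau_{h'}\tau_h$, the two routes around the square lead to the same state.
\end{itemize}
Thus the states are the vertices of a finite cover $\widehat X$ of $X$.

Finally, let two edges at a vertex $\hat u$ of $\widehat X$ be dual to hyperplanes that are equal or cross. Following these hyperplanes, we obtain a state over some vertex $v$ and a fork based over $v$ whose two paths both lead from this state to $\hat u$, and whose terminal edges lift to the given edges. Names on a carrier do not change as we move along it, so the two endpoints of the fork have the same name, namely that of $\hat u$. By (N1), the given edges are equal in the first case and span a square in the second. So $\widehat X$ is special.
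\end{proof}

Propositions~\ref{prop:scaffold} and~\ref{prop:cover} combine to give the following.

\begin{theorem}[Special covers of tame complexes]\label{thm:tame}
Every $n$-tame cube complex has a special cover whose degree is elementary in $n$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We use induction on $d$, the case $d=0$ being trivial. For each hyperplane $h$ of $\X$, the complex $h/\Stab(h)$ has dimension less than $d$, at most $dn$ cubes, and an $n$-hyperbolic universal cover. By induction, it has a special cover of elementary degree. So $X$ is tame with an elementary parameter, and Theorem~\ref{thm:tame} applies.
\end{proof}

The height of the tower in Theorem~\ref{thm:tame} does not depend on the dimension. This is important, because the cube complexes in the next section have no dimension bound independent of the manifold.

\section{Cubulations of bounded size}\label{sec:cubulation}

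Let $M=\HH^3/G$ be closed and orientable, with a triangulation by $t$ tetrahedra. Its volume is $O(t)$, and so is its diameter by \cite[Theorem~9.1]{AL}. The standard estimates for the radii of Margulis tubes then show that the inverse of its injectivity radius is elementary. By \cite{Scho}, its first Laplace eigenvalue $\lambda_1$ is at least a universal multiple of $\vol(M)^{-2}$.

\subsection{Surfaces of bounded genus}

Fix a small universal $\epsilon>0$, and let $R$ be large. A pair of pants in $M$ is \emph{good} if its three complex half-lengths are within $\epsilon$ of $R/2$. A closed geodesic is \emph{good} if its complex length is within $2\epsilon$ of $R$. A good pair of pants has a \emph{foot} on each cuff $\gamma$. This is a point of a flat torus $N^1(\sqrt\gamma)$, isometric to $\CC/(2\pi i\ZZ+\mathbf{hl}(\gamma)\ZZ)$, where $\mathbf{hl}$ denotes the half-length. We follow \cite[Section~2]{KW} for the conventions on non-primitive geodesics.

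\begin{theorem}[{\cite[Theorems~1.3 and~2.1]{KM}}]\label{thm:KM}
Suppose that $R$ exceeds a constant depending only on $\epsilon$. Let a closed surface be assembled from good pants so that the two feet on each cuff differ by $1+i\pi$, up to an error smaller than $\epsilon/R$. Then its fundamental group injects as a quasi-Fuchsian group. This group is $K$-quasiconformally conjugate to a Fuchsian group with half-lengths $R/2$ and twists $1$, where $K\to1$ as $\epsilon\to0$.
\end{theorem}

The constants in this theorem are independent of $M$. The manifold only affects how large $R$ must be for such an assembly to exist, so we repeat that part of the argument with explicit errors.

\begin{proposition}[Surfaces of bounded genus]\label{prop:surfaces}
For some elementary $R$, there is a finite collection of surfaces as in Theorem~\ref{thm:KM}, with an elementary total number of pants, that has the following property. For each geodesic line in $\HH^3$ and each point $p$ on it, some translate of one of their limit sets has a convex hull that separates the ends of the line, and meets the line only within distance $1$ of $p$.
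\end{proposition}
\begin{proof}
All implied constants in this proof are universal.

\paragraph{Counting lattice points.}
Let $\mathbf G=\mathrm{PSL}_2(\CC)$, let $o\in\HH^3$, and let $V$ be the volume of $G\backslash\mathbf G$. The only non-trivial non-tempered irreducible unitary representations of $\mathbf G$ are the spherical complementary series. By \cite{CHH}, smooth functions of mean zero therefore satisfy
\[
|\langle gf,f'\rangle|=O\bigl(e^{-q\dist(o,go)}\,\|f\|\,\|f'\|\bigr).
\]
Here $\|\cdot\|$ is a Sobolev norm of universal order, and $q$ is a universal multiple of $\min(1,\lambda_1)$.

Let $\mathcal O$ be the ball of radius $\eta=R^{-16}$ about the identity, and take $R$ large enough that $\eta$ is much smaller than the injectivity radius. For a bounded Borel set $B\subseteq\mathbf G$, let $B^+=\mathcal OB\mathcal O$ and $B^-=\{b:\mathcal Ob\mathcal O\subseteq B\}$. Given $g,g'\in\mathbf G$, let $f$ and $f'$ be smooth bumps of integral $1$ on the images of $g\mathcal O$ and $g'\mathcal O$. By unfolding, $\int_B\langle bf',f\rangle\,db$ is an average over $u,u'\in\mathcal O$ of the number of elements of $G$ in $guBu'^{-1}g'^{-1}$. Apply this to $B^-$ and $B^+$. If all elements of $B^+$ move $o$ by at least $R/4$, we get
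\begin{equation}\label{eq:count}
(1-\theta)\vol(B^-)\le V\cdot\#(G\cap gBg'^{-1})\le(1+\theta)\vol(B^+),
\end{equation}
where $\theta=O(V\eta^{-O(1)}e^{-qR/4})$. We can choose $R$ to be elementary, to satisfy the conditions so far, and to ensure that $\theta\le R^{-8}$.

\paragraph{Distribution of feet.}
Let $\gamma$ be a good geodesic. An orthogeodesic from $\gamma$ to itself is described by its two normal vectors $x,y\in N^1(\gamma)$ and its complex length $w$. These are coordinates on $\mathbf G$, in which Haar measure is a multiple of $|\sinh w|^2\,dx\,dy\,dw$. Centre a box of side $R^{-8}$ in these coordinates by a suitable choice of $g$ and $g'$. When $\operatorname{Re}w\ge1$, multiplication by $\mathcal O$ on either side then changes the coordinates by $O(\eta)$. By \eqref{eq:count}, if $\operatorname{Re}w\ge R/3$, the number of orthogeodesics in the box is $(1+O(R^{-8}))/V$ times its Haar measure.

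We now use some hyperbolic trigonometry that is independent of $M$; see \cite[Section~3]{KW}. A good pair of pants with a marked cuff $\gamma$ is determined by the simple orthogeodesic from that cuff to itself. The other two half-lengths are functions of $(y-x,w)$. The pants are good exactly when $(y-x,w)$ lies in a certain region, which is uniformly bi-Lipschitz to a bidisc of radius $\epsilon$ and on which $\operatorname{Re}w=R/2+O(1)$. The foot is a uniformly Lipschitz function of $(x,y)$ that commutes with translating $x$ and $y$ together.

Both the region and the measure are invariant under these translations. Summing over boxes, we find a constant $c_\gamma>0$ such that the number of feet in any square of side about $R^{-4}$ in $N^1(\sqrt\gamma)$ is $(1+O(R^{-4}))\,c_\gamma$ times its area.

\paragraph{Assembling the surfaces.}
The torus $N^1(\sqrt\gamma)$ has sides of length $2\pi$ and about $R/2$. Passing from a set of at most two thirds of the total area to its $\epsilon/(2R)$-neighbourhood increases the area by a proportion of order at least $\epsilon R^{-2}$. This dominates the error $O(R^{-4})$. Hall's marriage theorem therefore gives a permutation of the pants with marked cuff $\gamma$ that shifts each foot by $1+i\pi$, up to an error smaller than $\epsilon/R$.

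As in \cite{KM}, take every good pair of pants once with each orientation, and glue according to these permutations. The number of pants is elementary, since each is generated by two elements that move a base point by an elementary distance.

\paragraph{Separating a line.}
Let $\Pi$ be the plane through $p$ perpendicular to the given line. Let $g_R$ be a translation of length $R$ along a geodesic through $o$. Apply \eqref{eq:count} to $\mathcal O'g_R\mathcal O'$, where $\mathcal O'$ is a ball of radius a small multiple of $\epsilon$. This gives a good geodesic $\gamma$ with a lift passing close to $p$ in a direction nearly tangent to $\Pi$. By the count above, there is a good pair of pants whose simple orthogeodesic leaves this lift close to $p$, again nearly tangent to $\Pi$.

The limit set of the corresponding surface contains the endpoints of this lift, and those of the lift at the far end of the orthogeodesic. Seen from $p$, it therefore passes close to three well-separated points of $\partial\Pi$. It is also the image of a round circle under a $K$-quasiconformal map. By compactness of normalised quasiconformal maps, if $\epsilon$ is small enough then the limit set is uniformly close to $\partial\Pi$ as a parametrised curve. The statement follows.
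\end{proof}

\subsection{The dual cube complex}

\begin{proposition}[A tame cubulation]\label{prop:cubulation}
There is an $n$-tame cube complex $X$ with $\pi_1(X)=G$, together with an equivariant $(n,n)$-quasi-isometry $\HH^3\to\X$, where $n$ is elementary in $t$.
\end{proposition}
\begin{proof}
Consider the convex hulls of all translates of the limit sets from Proposition~\ref{prop:surfaces}. For each such hull and each of its two complementary components $U$, take the wall $\{U,\HH^3\setminus U\}$. Let $\X$ be the dual cube complex \cite{Sa,HrW}. No element of $G$ exchanges the sides of a wall, since one side is open and the other is not.

The quasiconformal conjugacy in Theorem~\ref{thm:KM} extends to an equivariant quasi-isometry of $\HH^3$ with universal constants. So each surface group acts on its hull with a quotient of elementary diameter. It follows that an elementary number of hulls meet any unit ball, and that each surface group has elementary index in the stabilisers of its walls.

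Crossing walls have intersecting hulls, and pairwise intersecting convex subsets of $\HH^3$ all meet a ball of universal radius \cite{CDV}. Maximal cubes correspond to maximal families of pairwise crossing walls, so $\X$ has an elementary number of orbits of cubes.

By Proposition~\ref{prop:surfaces}, two points at distance $r$ are separated by at least $r/3-2$ walls. They are separated by at most an elementary multiple of $r+1$ walls. Hence the natural map $\HH^3\to\X$ is an equivariant quasi-isometry with elementary constants. In particular, $\X$ is hyperbolic with an elementary constant. The action of $G$ is proper, and it is free because $G$ is torsion-free. Let $X=\X/G$.

It remains to find the complexes $\Sigma$. Each Fuchsian surface in Theorem~\ref{thm:KM} is bi-Lipschitz, with an elementary constant, to a surface tiled by regular right-angled hexagons; to see this, remove the twists and change the cuff lengths. Its fundamental group then lies in the symmetry group of the hexagonal tiling of $\HH^2$. That fixed group has a finite-index subgroup acting on the dual square complex with special quotient, namely the commutator subgroup of the reflection group of the hexagon. Intersecting with this subgroup gives $\Sigma$, with an elementary number of cubes. The composition $\widetilde\Sigma\to\HH^3\to\X\to N(h)$, where the last map is the gate map, is the required quasi-isometry.
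\end{proof}

\section{Fibres in covers of bounded degree}\label{sec:fibres}

\subsection{Taut normal surfaces and their guts}

In this subsection, $M$ is a closed orientable hyperbolic $3$-manifold with a simplicial triangulation $\mathcal T$. An oriented incompressible surface is \emph{taut} if it minimises the Thurston norm in a non-zero homology class and no union of its components is null-homologous. It is \emph{lw-taut} if it also has the least weight among the taut surfaces in its class, where the weight is the number of intersections with $\mathcal T^{(1)}$.

A face of the cone of normal coordinates is \emph{lw-taut} if the surfaces it carries can be oriented so that they are all lw-taut, and their homology classes are additive under normal sum. It is \emph{complete} if, in addition, it carries every lw-taut normal surface that is homologous to a surface it carries.

\begin{theorem}[{\cite[Sections~2 and~3]{TW}}]\label{thm:TW}
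Every non-zero class in $H_2(M;\ZZ)$ is represented by an lw-taut normal surface. The minimal face carrying such a surface is lw-taut, and every lw-taut face is contained in a complete one.
\end{theorem}

\begin{lemma}[Lifting to a double cover]\label{lem:lift}
The preimage $\widehat F$ of an lw-taut normal surface $F$ in a double cover is lw-taut.
\end{lemma}
\begin{proof}
Let the complexity of a surface be the pair consisting of $-\chi$ and the weight, ordered lexicographically. Let $S$ be an lw-taut normal surface homologous to $\widehat F$, and let $\sigma$ be the deck involution. A complete face carries both $S$ and $\sigma S$, so their normal sum is lw-taut.

This sum can be taken to be $\sigma$-invariant. Its orientation is also invariant, since otherwise some union of its components would be null-homologous. It therefore descends to an incompressible surface in the class $2[F]$, with no null-homologous union of components, and with the same complexity as $S$. Since $2F$ is lw-taut, this complexity is at least that of $2F$, which equals that of $\widehat F$. Hence $\widehat F$ minimises the norm and has weight at most that of $S$. It has no null-homologous union of components, because discarding one would reduce the weight.
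\end{proof}

Let $F$ be a normal surface. It cuts each tetrahedron into pieces. Those lying between two parallel normal discs form the \emph{parallelity bundle}, and the others form the \emph{guts}.

We record the guts by a graph $\Gamma(F)$, whose nodes are the vertices and triangles of $\mathcal T$. Let $e$ be an edge of $\mathcal T$. Each endpoint of $e$ \emph{marks} the component of $e\setminus F$ containing it. Each triangle containing $e$ marks the component lying in its central region, that is, the region meeting all three sides. Whenever two nodes mark the same component of $e\setminus F$, we join them by an arc. We map $\Gamma(F)$ to $M$ by sending nodes to barycentres, and this arc through the midpoint of $e$. The graph has three properties.
\begin{itemize}
\item[(G1)] The presence of each possible arc is a homogeneous linear equation in the normal coordinates of $F$.
\item[(G2)] The map $\Gamma(F)\to M$ is homotopic into $M\setminus F$.
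\item[(G3)] If all loops in $\Gamma(F)$ are null-homotopic in $M$, then so are all loops in the guts.
\end{itemize}
For (G1), note that the position of the component marked by a triangle is the number of normal arcs cutting off one end of $e$ in that triangle. Property (G2) is clear.

For (G3), a gut piece is a corner at a vertex, or contains the central regions of two or four faces. In each case its nodes are connected by arcs within the tetrahedron, and they mark every component of $\mathcal T^{(1)}\setminus F$ in the piece. Two gut pieces that meet share such a component. So every loop in the guts is homotopic to a loop in $\Gamma(F)$.

\begin{lemma}[Perturbing a taut surface]\label{lem:perturb}
For each lw-taut normal surface $F$, there is an lw-taut normal surface $F'$ such that $\Gamma(F')\subseteq\Gamma(F)$, and all loops in $\Gamma(F')$ vanish in $H_1(M;\RR)$.
\end{lemma}
\begin{proof}
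Each lw-taut face maps linearly onto a closed rational cone in $H_2(M;\RR)$. There are finitely many such cones and they contain all integral classes, so those of full dimension cover $H_2(M;\RR)$. Choose one containing $[F]$, and enlarge the corresponding face to a complete face $\mathcal C$. Then $\mathcal C$ carries $F$, and the surfaces it carries span $H_2(M;\RR)$.

Choose an integral point $F'$ of $\mathcal C$ that is projectively close to $F$, and that satisfies only those equations in (G1) that hold on all of $\mathcal C$. Then $\Gamma(F')\subseteq\Gamma(S)$ for every surface $S$ carried by $\mathcal C$, including $F$. By (G2), each loop in $\Gamma(F')$ has intersection number zero with every such $S$. Poincar\'e duality completes the proof.
\end{proof}

\begin{lemma}[Inessential guts give a fibration]\label{lem:fibre}
Let $F$ be a taut normal surface such that all loops in $\Gamma(F)$ are null-homotopic. Then $M$ has a fibred cover of degree at most $2$.
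\end{lemma}
\begin{proof}
Let $N$ be a component of $M$ cut along $F$, and let $S$ be a component of $\partial N$. By (G3) and incompressibility, a regular neighbourhood of the guts meets $S$ inside a union of disjoint discs. The complement $S^\circ$ of these discs is connected, and $\pi_1(S^\circ)$ surjects onto $\pi_1(S)$. Following the fibres of the parallelity bundle gives an orientation-reversing embedding $f\colon S^\circ\to\partial N$, homotopic in $N$ to the inclusion.

Let $P$ be a plane covering $S$ in the boundary of the universal cover $\widetilde N$. The preimage of $S^\circ$ in $P$ is connected, so the fibres lead from it to a single boundary plane $P'$, which is invariant under $\pi_1(S)$. If $P'=P$, then $f$ induces the same map to $H_1(S)$ as the inclusion, while reversing intersection numbers. This is impossible, so $P'\ne P$.

The manifold $\widetilde N/\pi_1(S)$ thus has two distinct closed boundary components whose inclusions are homotopy equivalences. They are homologous up to sign, so they make up the whole boundary. Hence $\partial\widetilde N=P\cup P'$.

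It follows that the tree dual to the preimage of $F$ in $\HH^3$ is a line. A subgroup of index at most $2$ in $\pi_1(M)$ acts on it by translations, with a surface group as kernel. By Stallings' theorem \cite{St}, the corresponding cover is fibred.
\end{proof}

\subsection{Towers of double covers}

We call a double cover \emph{integral} if it is defined by the reduction modulo $2$ of an integral cohomology class. Loops that vanish in real homology lift to loops in an integral double cover. The following is a quantitative form of an argument from \cite{A08}.

\begin{lemma}[Opening short loops]\label{lem:tower}
Let $X_0$ be a connected special cube complex with at most $n$ cubes. There is a tower $X_m\to\dots\to X_0$ of integral double covers, with $m$ elementary in $n$, such that no essential loop of length at most $n$ in $X_0$ has a closed lift to $X_m$.
\end{lemma}
\begin{proof}
Each hyperplane is two-sided, so it defines an integral cohomology class. First consider one essential based loop $\gamma$ of length at most $n$, which we may assume lifts to a geodesic in the universal cover. If $\gamma$ crosses some hyperplane an odd number of times, then its lifts to the corresponding double cover are not closed.

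Otherwise, choose two edges of $\gamma$ that are dual to the same hyperplane $h$ and are as close together as possible. The subpath between them crosses each hyperplane at most once. It crosses some hyperplane $h'$ that does not cross $h$; if not, specialness would force the geodesic to cross a lift of $h$ twice. In the double cover defined by $h'$, the two edges lift to edges dual to distinct hyperplanes. So the lift of $\gamma$ crosses more distinct hyperplanes than $\gamma$ does. Repeating this, we obtain a tower of height at most $n$ in which one lift of $\gamma$ is not closed.

The subgroup at the top of this tower has at most $2^n$ conjugates, and there is an elementary number of loops $\gamma$. A component of the pull-back of an integral double cover is again an integral double cover, or is trivial. We can therefore stack all the conjugate towers for all the loops. The subgroup at the top is normal and contains none of the loops $\gamma$.
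\end{proof}

\subsection{Fibred covers of elementary degree}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Proposition~\ref{prop:cubulation} and Theorem~\ref{thm:tame}, there is a cover $M_0\to M$ of elementary degree whose fundamental group is that of a special cube complex $X_0$ of elementary size. The universal covers of $M_0$ and $X_0$ are equivariantly quasi-isometric, with elementary constants.

Subdividing the Voronoi decomposition of a net much finer than the injectivity radius, we obtain a simplicial triangulation of $M_0$ with an elementary number $t_0$ of tetrahedra, each of diameter at most $1$. Every loop in $M_0$ of length at most $12t_0$ corresponds to a conjugacy class of elementary length in $X_0$. By Lemma~\ref{lem:tower}, there is a tower of integral double covers
\[
M_m\to\dots\to M_1\to M_0,
\]
with $m$ elementary, such that every loop of length at most $12t_0$ in $M_m$ is null-homotopic. The same lemma shows that $b_1(M_0)>0$. We give each $M_i$ the lifted triangulation.

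We claim that each $M_i$ contains an lw-taut normal surface $F_i$ such that every component of $\Gamma(F_i)$ has at most $6t_0$ nodes, and all loops in $\Gamma(F_i)$ vanish in $H_1(M_i;\RR)$. For $i=0$, this follows from Theorem~\ref{thm:TW} and Lemma~\ref{lem:perturb}, since there are at most $6t_0$ nodes in total. Given $F_i$, its preimage $\widehat F_i$ in $M_{i+1}$ is lw-taut by Lemma~\ref{lem:lift}. As the double cover is integral, each component of $\Gamma(\widehat F_i)$ maps isomorphically onto a component of $\Gamma(F_i)$. Applying Lemma~\ref{lem:perturb} to $\widehat F_i$ gives $F_{i+1}$, which proves the claim.

Each embedded cycle in $\Gamma(F_m)$ has at most $6t_0$ arcs. It is therefore homotopic to a loop of length at most $12t_0$ in $M_m$, and so it is null-homotopic. Hence all loops in $\Gamma(F_m)$ are null-homotopic. By Lemma~\ref{lem:fibre}, the manifold $M_m$ has a fibred cover of degree at most $2$. Its degree over $M$ is at most $2^{m+1}$ times the degree of $M_0$, which is elementary in $t$.
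\end{proof}

\end{document}
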